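\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bG}{\mathbf G}
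\newcommand{\bM}{\mathbf M}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\di}{\mathsf d}
\newcommand{\II}{\mathrm{II}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\arccosh}{\operatorname{arccosh}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\les}{\lesssim}

\title[Breakup of compressible drops]{Finite-time breakup and coalescence of drops for the 3D compressible free-boundary Euler equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
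We construct solutions of the three-dimensional compressible free-boundary Euler equations with surface tension in which a smooth drop splits into two drops in finite time. The neck joining the two halves collapses to a point in the shape of a catenoid. The curvature blows up, while the density, the velocity, and the mean curvature stay close to their equilibrium values. The flow is smooth except at one point of space-time, and it conserves mass and energy through the change of topology. We also show that two drops which come into contact can either rebound or merge, so that uniqueness fails. The results hold for every positive surface tension and every barotropic equation of state that admits a round drop at rest with positive sound speed.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove that a drop of compressible liquid, subject to no force other than its own pressure and surface tension, can break into two drops in finite time (Theorem~\ref{main_theorem} below). The initial data are $C^\infty$, and the solution is continued past the singularity.

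The motion of the drop is governed by
\begin{subequations}\label{Euler}
\begin{alignat}{2}
\partial_t u+\nabla_u u+\varrho^{-1}\nabla p&=0 &\quad&\text{in }\Om(t),\\
\partial_t\varrho+\dive(\varrho u)&=0 &&\text{in }\Om(t),\\
p&=p(\varrho) &&\text{in }\Om(t),\\
p&=\si\cH &&\text{on }\Si(t),\label{Euler_p}\\
V&=u\cdot n &&\text{on }\Si(t).
\end{alignat}
\end{subequations}
Here $\Om(t)\subset\RR^3$ is the bounded region filled by the fluid, and $u$, $\varrho$, $p$ are the velocity, density, and pressure. The surface $\Si(t)=\partial\Om(t)$ has outer unit normal $n$, normal velocity $V$, second fundamental form $\II$, and mean curvature $\cH=\dive_\Si n$. The constant $\si>0$ is the surface tension.

We only require that $p$ be smooth near some density $\bar\varrho>0$ at which $p(\bar\varrho)>0$ and $p'(\bar\varrho)>0$. The ball of radius $2\si/p(\bar\varrho)$, filled with fluid at rest with density $\bar\varrho$, is then an equilibrium. This covers the laws $p=\alpha\varrho^\gamma-\beta$ with $\alpha,\gamma>0$ and $\beta\in\RR$. After a choice of units of length, time, and mass, we have $\bar\varrho=1$ and
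\begin{equation}\label{normalization}
p(1)=2\si,\qquad p'(1)=1 .
\end{equation}

\begin{notation}
We write $x=(x',x_3)$, $R=|x'|$, and $e_3=(0,0,1)$. An object is \emph{symmetric} if it is invariant under rotations about the $x_3$-axis and under the reflection $x_3\mapsto-x_3$. A \emph{smooth solution} is one for which $\Si(t)$ is a smooth family of embedded surfaces and $u$, $\varrho$ are $C^\infty$ up to the boundary. Its mass and energy are
\[
\int_{\Om(t)}\varrho,\qquad\int_{\Om(t)}\Bigl(\frac12\varrho|u|^2+\varrho\, e(\varrho)\Bigr)+\si|\Si(t)|,\qquad\text{where }e'(\varrho)=\frac{p(\varrho)}{\varrho^2}.
\]
\end{notation}

Our main result is the following.

\begin{theorem}[Breakup]\label{main_theorem}
Let $\si>0$, let $p$ satisfy \eqref{normalization}, and let $\ep_0>0$. There exist $T>0$ and a symmetric irrotational flow $(\Om(t),u,\varrho)$, $|t|\le T$, which is a smooth solution of \eqref{Euler} on $[-T,0)$ and on $(0,T]$ and has the following properties.

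(i) For $t<0$ the domain $\Om(t)$ is connected and is bounded by an embedded sphere.

(ii) For $t\ge0$ the domain $\Om(t)$ is the union of two balls centered at $\pm e_3$. Their radius is $1$ at $t=0$ and $1-e^{-1/t}$ for $t>0$.

(iii) As $t\uparrow0$, the dilated surfaces $e^{1/|t|}\Si(t)$ converge locally smoothly to the catenoid $\{R=\cosh x_3\}$, with the fluid on the side of the axis, and
\[
\max_{\Si(t)}|\II|=\bigl(\sqrt2+o(1)\bigr)e^{1/|t|}.
\]

(iv) Away from the point $(t,x)=(0,0)$, the free boundary, $u$, and $\varrho$ are smooth across $t=0$. We have $|u|+|\varrho-1|\le\ep_0$ everywhere, and $\cH\to2$ uniformly on $\Si(t)$ as $t\to0$. The mass and the energy are constant on $[-T,T]$.
\end{theorem}

Since \eqref{Euler} is reversible, the same flow describes the merging of two drops. In this direction of time the evolution is not unique.

\begin{theorem}[Coalescence and rebound]\label{second_theorem}
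Under the same hypotheses there exist $T>0$ and two flows on $[-T,T]$, both smooth solutions of \eqref{Euler} for $t\neq0$ and both satisfying (iv), which coincide for $t\le0$. For $t<0$ the fluid fills two balls at positive distance. For $t>0$ it again fills two balls at positive distance in the first flow, and it fills a connected domain in the second.
\end{theorem}

By \eqref{Euler_p}, a bound on the density is a bound on the mean curvature. This is the source of the boundary regularity in the a priori estimates of Disconzi and Kukavica \cite{DK}, which hold on a short time interval. Theorem~\ref{main_theorem} shows that the mechanism does not prevent a later breakdown of the surface, even if the density and the velocity remain uniformly close to those of a fluid at rest. Note that $\int_{-T}^0\norm{\nabla u}_{L^\infty}=\infty$ for our solutions, because the waist of the neck is a material circle whose length tends to zero.

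We make no claim of stability or genericity. The neck has a strongly unstable mode, and the data are selected so as not to excite it. In particular, the singularity is not the self-similar one, with neck radius of order $|t|^{2/3}$ and unbounded velocity, found numerically for incompressible inviscid drops by Day, Hinch, and Lister \cite{DHL}. See \cite{Eggers} for the physical background.

We turn to earlier mathematical work, beginning with the incompressible equations. Castro, C\'ordoba, Fefferman, Gancedo, and G\'omez-Serrano \cite{CCFGG,CCFGG2} and Coutand and Shkoller \cite{CS} constructed splash singularities. In these the surface stays regular and touches itself across the vacuum. Fefferman, Ionescu, and Lie \cite{FIL} proved that a planar two-fluid interface which stays regular cannot pinch the fluid. Recently, Luo and Yang \cite{LY} constructed flows, with or without surface tension, in which a tubular cavity collapses onto a circle. There the vacuum region disappears, the pressure is unbounded, and the continuation given in \cite{LY} loses energy. Breakdown criteria with surface tension are proved in \cite{JL,HLY}, and self-similar capillary waves are studied in \cite{CCGGP}. For geometric flows, we mention the pinch-off for surface diffusion in \cite{Wheeler} and the singularities of mean curvature flow with bounded mean curvature in \cite{Velazquez,Stolarski}.

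For compressible liquids, the theory of the free surface has been essentially local in time. Well-posedness is due to Lindblad \cite{Lindblad} and Trakhinin \cite{Trakhinin} for $\si=0$, and to Coutand, Hole, and Shkoller \cite{CHS} for $\si>0$. Estimates at the $H^3$ level were obtained in \cite{DK}, and further results include \cite{DL,HLW,LZ}. Shocks and implosions can form inside a compressible fluid \cite{Sideris,Christodoulou,MRRS}, but they do not involve the boundary. We are not aware of an earlier construction of a solution of \eqref{Euler} that changes its topology.

\begin{assumption}{\it
From now on \eqref{normalization} holds and time runs in the direction of coalescence, so that the neck is present for $t>0$. All objects are symmetric, except those defined on a single ball, which are only rotationally invariant. All statements concern sufficiently small $t$.}
\end{assumption}

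\subsection{Strategy and organization of the paper}
We join two unit balls by a catenoid of waist radius $r(t)=e^{-1/t}$. Such a neck has zero mean curvature, so it needs no large pressure. It acts on each ball as a point force of size $2\pi\si r$, and it fits between the balls only if their distance has a specific value. We produce this distance by sending a spherical sound wave from the interior of each ball to its surface. Because $r$ is flat at $t=0$, a time derivative costs only a power of $\log(1/r)$.

Section~\ref{sec_aux} collects the tools. In Section~\ref{sec_app} we build an approximate solution whose error is smaller than every power of $r$, and we show that its velocity gradient is $O(\dot r/r)$. Section~\ref{sec_energy} treats the linearized equations. Their energy has exactly one negative direction, with growth rate of order $r^{-2}$. We fix this mode at the final time. All other modes grow at most like a power of $r$, thanks to the bound on the velocity gradient. In Section~\ref{sec_conclusion} a Nash--Moser iteration removes the error.

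Several ingredients are borrowed. Joining spheres by small catenoids is classical for surfaces of constant mean curvature \cite{Kapouleas,MP}. The rank-one regularization of the point force comes from the theory of point interactions \cite{AGHH}, and solving a one-dimensional hyperbolic system sideways comes from control theory \cite{Cirina}. Constructing a singular solution from the singular time, starting with an accurate approximation, follows \cite{Merle,KST}. As in \cite{CHS,DK}, we differentiate in time and recover space derivatives from elliptic estimates. Finally, we use Alinhac's good unknown \cite{Alinhac} and Zehnder's approximate inverses \cite{Zehnder}, in an iteration modeled on \cite{SR}. Apart from standard elliptic estimates and the local theory of hyperbolic systems without boundary, the proof is self-contained.

\section{Auxiliary results}\label{sec_aux}

We look for potential flows. Given a family of domains $\Om(t)$ and a function $\phi$ with small first derivatives, define $u$ and $\varrho$ by
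\[
u=\nabla\phi,\qquad\int_1^\varrho\frac{p'(s)}{s}\,ds=-\partial_t\phi-\frac12|\nabla\phi|^2 .
\]
The momentum equation then holds identically. Hence \eqref{Euler} is equivalent to the vanishing of the \emph{residual}
\begin{equation}\label{residual}
F=(F_0,F_1,F_2)=\bigl(\partial_t\varrho+\dive(\varrho u),\ V-u\cdot n,\ \si\cH-p\bigr).
\end{equation}
The first component is defined in $\Om$ and the other two on $\Si$. We record that
\begin{equation}\label{wave}
p'(\varrho)\,\varrho^{-1}F_0=p'(\varrho)\Delta\phi-\partial_t^2\phi-2u\cdot\nabla\partial_t\phi-u^iu^j\partial_{ij}\phi .
\end{equation}

\begin{notation}
Throughout,
\[
r=e^{-1/t},\qquad\ka=\dot r/r=t^{-2},\qquad\ell=r^{2/3},\qquad\di=(r^2+|x|^2)^{1/2}.
\]
The number $\de\in(0,1/6]$ is fixed in Lemma~\ref{lemma_ball}. The function $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We write $X\les Y$ for $X\le CY$ with $C$ independent of $t$, and $o(1)$ refers to $t\to0$. For a symmetric bilinear form we abbreviate $Q(\mu)=Q(\mu,\mu)$, and we use the same letter for the associated operator.

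We write $f=\cO(r^a\di^{a'})$ if, for all $i,j\ge0$ and $\ep>0$,
\[
|\partial_t^j\nabla^if|\le C_{i,j,\ep}\,r^{a-\ep}\di^{a'-i}.
\]
On a moving surface, $\nabla$ is tangential and $\partial_t$ is the normal time derivative. Thus $t^{-1}$ and $\log\di$ are $\cO(1)$. We write $\cO(r^\infty)$ if the bound holds for every $a$. The symbol $O(\cdot)$ keeps its usual meaning. Residuals are measured in the classes
\[
\cY^a=\cO(r^a\di^{-2})\times\cO(r^a\di^{-1})\times\cO(r^a\di^{-2}).
\]
A triple which is $\cO(r^a)$ belongs to $\cY^{a+\de}$ in any region where $\di\les r^\de$.
\end{notation}

\subsection{Necks}
Let $\cB=\{|x-e_3|<1\}$. Its lower hemisphere is the graph of $k(R)=1-\sqrt{1-R^2}$. Let $\cC$ be the catenoid $R=r\cosh s$, $x_3=rs$, with angular coordinate $\vartheta$. The linearization of $\cH$ under a normal displacement is the Jacobi operator $J=-\Delta_\Si-|\II|^2$. On $\cC$ the metric is $r^2\cosh^2s\,(ds^2+d\vartheta^2)$, and on rotationally invariant functions
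\[
J_\cC=-(r\cosh s)^{-2}\bigl(\partial_s^2+2\sech^2s\bigr).
\]
The kernel of this operator is spanned by $\tanh s$ and
\begin{equation}\label{Jacobi_field}
\zeta_\cC=1-s\tanh s=1-\log(2R/r)+\cO(r^2\di^{-2}),
\end{equation}
where the last expression is valid for $R\ge2r$.

Define a symmetric surface $\Si_0(t)=\partial\Om_0(t)$ as follows. Its upper half starts as the graph
\[
x_3=\chi(8R)\,r\arccosh(R/r)+\bigl(1-\chi(R/\ell)\bigr)k(R),\qquad r\le R\le1/2,
\]
and continues as $\partial\cB$. Near the origin we use on $\Si_0$ the coordinate $s$ defined by $R=r\cosh s$, with the sign of $x_3$. For $R\le1/8$, the metrics of $\Si_0$ and $\cC$ differ by a relative error $\cO(r+\di^2)$, and the values of $|\II|^2$ differ by $\cO(1+r\di^{-2})$. Therefore
\begin{equation}\label{J_comparison}
(J-J_\cC)\zeta=\cO(r^a)+\cO(r^{a+1}\di^{-2})\quad\text{there, if }\zeta=\cO(r^a).
\end{equation}

A family $\Om(t)$ is called \emph{necked} if $\Si(t)$ is the normal graph over $\Si_0(t)$ of a function which is $\cO(r\di^\de)$. The graph inherits the coordinates $(s,\vartheta)$.

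\begin{lemma}\label{lemma_geometry}
Let $\Om(t)$ be necked.

(i) The surface $\Si(t)$ is an embedded sphere, and $r^{-1}\Si(t)$ converges locally smoothly to the unit catenoid. Each sheet of $\Si$, with the adjacent part of $\Om$, has uniformly bounded geometry at the scale $\di$.

(ii) On $\Si\cap\{|x|\le1/10\}$, the height $x_3$ increases with $s$, and $|x_3|\gtrsim r+R^2$ where $R\ge2r$. The metric equals that of $\cC$ up to a relative error $o(1)+O(\di^2)$, and
\[
|\II|\le\frac{\sqrt2+o(1)}{r\cosh^2s}+C.
\]

(iii) We have $|\nabla^jV|\le C_j\,\ka\,r^{1/2}\di^{1/2-j}$ for all $j\ge0$.

(iv) With constants independent of $t$,
\begin{gather}
\norm{\vp}_{L^6(\Om)}+\norm{\vp}_{L^4(\Si)}\les\norm{\vp}_{H^1(\Om)},\label{Sobolev}\\
\int_\Si\di^{-1}\zeta^2\les\int_\Si\bigl(|\nabla\zeta|^2+\zeta^2\bigr),\qquad
\int_\Si r\di^{-3}\zeta^2\les\int_\Si\bigl(|\nabla\zeta|^2+r^2\di^{-4}\zeta^2\bigr).\label{Hardy}
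\end{gather}
\end{lemma}

\begin{proof}
For $\Si_0$, statements (i) and (ii) follow from the formula. Moreover, near the origin the derivative of $x_3$ along a meridian is at least $c(r/\di+\di)$. A function which is $\cO(r\di^\de)$ has $j$-th derivatives of size $o\bigl((r+\di^2)\di^{-j}\bigr)$, as one sees by separating the cases $\di\le r^{1/4}$ and $\di\ge r^{1/4}$. Hence (i) and (ii) persist.

The normal velocity of $\cC$ is $\dot r\zeta_\cC=O(\ka r\log(2\di/r))$. The cutoff at $R\sim\ell$ contributes $O(\ka\ell^2)$ to $V$, and the graph function contributes $\cO(r\di^\de)$. This gives (iii).

For (iv), cover each half of $\Om$ and of $\Si$ by overlapping shells $\{\di\sim2^{-j}\}$. On these shells the Poincar\'e, Sobolev, and trace inequalities hold with scale-invariant constants. The means of $\vp$ on consecutive shells differ by at most $C2^{j/2}\norm{\nabla\vp}_{L^2}$, and those of $\zeta$ by at most $C\norm{\nabla\zeta}_{L^2}$, the norms being taken on the two shells. Summing these differences from the outermost shell gives $\norm{\vp/\di}_{L^2}\les\norm\vp_{H^1}$, hence \eqref{Sobolev}, and also the first inequality in \eqref{Hardy}. Summing from the innermost shell gives the second.
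\end{proof}

\subsection{Perturbation of a reference domain}
Let $\Om(t)$ be either a necked family or the fixed ball $\cB$. We extend a function $f$ from $\Si$ to $\Om$ by
\[
Ef(x)=\chi\bigl(C_0(\di^{-1}+t^{-2})\dist(x,\Si)\bigr)f(\pi(x)),
\]
where $\pi$ is the nearest point projection and $C_0$ is a large constant. A pair $w=(\xi,\psi)$ of functions on $\Si$ and on $\Om$ determines the map $\Theta_\xi=\id+E(\xi n)$, the domain $\Theta_\xi(\Om)$, and the potential $\psi\circ\Theta_\xi^{-1}$. Let $\cF(w)$ be the corresponding residual, composed with $\Theta_\xi$. The derivative of $\cF$ at $w=0$ is
\begin{equation}\label{L_def}
\cL(\zeta,\vp)=\bigl(\Delta\vp-\partial_t^2\vp,\ \partial_t\zeta-\partial_n\vp,\ \si J\zeta+\partial_t\vp\bigr).
\end{equation}
It maps $\cO(r^a)$ to $\cY^a$. We call $w$ \emph{small} if $\xi=\cO(r^\de\di)$ and $\partial_{t,x}\psi=\cO(r^\de)$.

\begin{lemma}\label{lemma_Taylor}
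Let $w'=\cO(r^a)$. If $w$ and $w'$ are small, then
\[
\cF(w+w')-\cF(w)-\cL w'\in\cY^{a+\de}.
\]
If two reference families are identified by a map $\id+\cO(r^\de\di)$, then their operators $\cL$, applied to $w'$, differ by an element of $\cY^{a+\de}$. Both statements are local.
\end{lemma}

\begin{proof}
By \eqref{residual} and \eqref{wave}, the triple $(\di F_0,F_1,\di F_2)$ is a smooth function, with coefficients $\cO(1)$, of $\di^{-1}E(\xi n)$, $\partial_{t,x}\psi$, and finitely many of their derivatives with respect to $\di\,\partial_{t,x}$. These arguments are $\cO(r^\de)$ for a small pair, and they are $\cO(r^a\di^{-1})$ for $w'$. The first claim follows from Taylor's formula, and the second from the chain rule.
\end{proof}

\subsection{Round drops with prescribed radius}

\begin{lemma}\label{lemma_radial}
Let $g$ be smooth near $t=0$ and vanish there to infinite order, and let $\ep_0>0$. For $|t|$ small, \eqref{Euler} has a smooth radial solution with domain $\{|x-e_3|<1-g(t)\}$ and with $|u|+|\varrho-1|\le\ep_0/2$. Its potential $\phi_\rad$ vanishes on the boundary at $t=0$. At depth $z=1-g(t)-|x-e_3|$, for $z$ small,
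\begin{equation}\label{radial_bound}
|\partial_{t,x}^j\phi_\rad|\le C_j\max_{i\le j}\ \sup_{|t'-t|\le2z}|g^{(i)}(t')|,\qquad j\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Replace $g$ by $\chi(|t|/\tau)g$, which tends to zero in every $C^j(\RR)$ as $\tau\to0$. On $\{z=0\}$ the boundary conditions say that the radial velocity is $-\dot g$ and that $p=2\si/(1-g)$. They determine the pair $U=(\partial_t\phi,\partial_n\phi)$ there, as a smooth function of $(g,\dot g)$ which vanishes at the origin.

For radial functions, \eqref{wave} and the equality of mixed derivatives form a $2\times2$ system for the time and radial derivatives $U$ of $\phi$. This system is strictly hyperbolic with $z$ as the evolution variable, its speeds are close to $\pm1$, and $U=0$ is a solution. For small $\tau$ it therefore has a smooth solution on $\RR\times\{0\le z\le1/2\}$ with the given data, as small as we wish in any fixed $C^j$ norm. Integration along characteristics gives \eqref{radial_bound}.

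It remains to fill in the center. Multiply $(\phi,\partial_t\phi)|_{t=0}$ by $\chi(4z)$, extend it to small compactly supported smooth data on $\RR^3$, and solve $F_0=0$ in $\RR^3$ for $|t|$ small. By finite speed of propagation, the two solutions agree near $z=1/8$. We use the first for $z\le1/8$ and the second for $z\ge1/8$.
\end{proof}

\subsection{An abstract linear system}
All of our linear evolution problems have the form
\begin{equation}\label{abstract}
\dot\mu=G\vp+A,\qquad\dot\vp=-Q\mu+B .
\end{equation}
Here $\vp\in\cV$ and $\mu\in\cM$, where $\cV$ and $\cM$ are separable Hilbert spaces and $\cM$ is continuously and densely embedded in $\cV^*$. The symmetric bounded forms $G(t)$ on $\cV$ and $Q(t)$ on $\cM$ depend smoothly on $t$. The first equation holds in $\cV^*$ and the second in $\cM^*$.

The pair $(\mu_j,\vp_j)=\partial_t^j(\mu,\vp)$ satisfies \eqref{abstract} with the sources
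\[
A_j=\partial_t^jA+\sum_{i=1}^j\binom jiG^{(i)}\vp_{j-i},\qquad B_j=\partial_t^jB-\sum_{i=1}^j\binom jiQ^{(i)}\mu_{j-i}.
\]
We set $N_j=\norm{\mu_j}_\cM+\norm{\vp_j}_\cV$ and
\[
\cE_j=G(\vp_j)+Q(\mu_j)+2\langle A_j,\vp_j\rangle-2\langle\mu_j,B_j\rangle .
\]
Testing the two equations with $\dot\vp_j$ and $\dot\mu_j$ and subtracting gives
\begin{equation}\label{energy_identity}
\dot\cE_j=\dot G(\vp_j)+\dot Q(\mu_j)+2\langle\dot A_j,\vp_j\rangle-2\langle\mu_j,\dot B_j\rangle .
\end{equation}

\begin{lemma}\label{lemma_abstract}
Suppose that, on a compact time interval and for some fixed $\mu^0\in\cM$,
\[
c\norm\vp_\cV^2\le G(\vp)+\langle\mu^0,\vp\rangle^2,\qquad c\norm\mu_\cM^2\le Q(\mu)+C\norm\mu_{\cV^*}^2 .
\]
If $(A,B)$ is smooth with values in $\cV^*\times\cM^*$ and vanishes for $t\le t_1$, where $t_1$ is an interior point, then \eqref{abstract} has a solution which is smooth with values in $\cM\times\cV$ and vanishes for $t\le t_1$.
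\end{lemma}

\begin{proof}
Take increasing finite-dimensional spaces $\cM_n\ni\mu^0$ with dense union, and let $\cV_n$ be the image of $\cM_n$ under the Riesz map $\cV^*\to\cV$. The pairing of $\cM_n$ with $\cV_n$ is nondegenerate. Hence \eqref{abstract}, posed in $\cM_n\times\cV_n$ and tested against $\cV_n\times\cM_n$, is an ODE, and its solution satisfies \eqref{energy_identity}. The equations also bound the time derivatives of $\langle\mu^0,\vp_j\rangle$ and $\norm{\mu_j}_{\cV^*}$ by $C(N_j+\norm{A_j}_{\cV^*}+\norm{B_j}_{\cM^*})$. Add a large multiple of the squares of these two quantities to $\cE_j$. Gronwall's inequality and induction on $j$ then bound each $N_j$ uniformly in $n$, and we pass to the limit.
\end{proof}

\section{The approximate solution}\label{sec_app}

We use the two regions
\[
\cU=\{|x-e_3|\ge1-t\}\cap\{|x+e_3|\ge1-t\},\qquad\cU'=\{\dist(x,\Si(t))\le t^2\}.
\]
The function $\phi_\rad$ is extended evenly to the lower ball. In this section we prove the following.

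\begin{proposition}\label{prop_app}
There is a function $g=\cO(r)$, positive for $t>0$, with the following property. Extend it by $g(0)=0$ and $g(t)=e^{-1/|t|}$ for $t<0$, and let $\phi_\rad$ be given by Lemma~\ref{lemma_radial}. Then there exist a necked family $\Om_\app(t)$ and a potential $\phi=\phi_\app$ whose residual is $\cO(r^\infty)$ and such that
\begin{equation}\label{app_structure}
\phi=\cO(r)\ \text{ and }\ \nabla\phi=\cO(r\di^{\de-1})\ \text{ in }\cU',\qquad\phi=\phi_\rad+\cO(r)\ \text{ outside }\cU'.
\end{equation}
Moreover,
\begin{equation}\label{velocity_bound}
|\nabla^ju|\les\ka\,r^{1/2}\di^{1/2-j}\ \text{ in }\cU'\text{ for }j\le2,\qquad|\nabla u|\les\ka\ \text{ in }\Om_\app .
\end{equation}
\end{proposition}

\subsection{A point force on a ball}
Fix a smooth radial function $\Gamma_0$ on $\RR^2$ which equals $-\log|x'|$ for $|x'|\ge1$. Put $m_0=-\Delta\Gamma_0/2\pi$, so that $\int m_0=1$, and let $\gamma=\int m_0\Gamma_0$. With $b=r^{2\de}$, define
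\[
\Gamma=\Gamma_0(x'/b)-\log b,\qquad m=b^{-2}m_0(x'/b),\qquad\Lambda=\log(2b/r)-\gamma-1\sim t^{-1}.
\]
Both $m$ and $\Gamma+\log R$ vanish for $R\ge b$. We regard them as functions on the lower hemisphere of $\partial\cB$, extended by zero. On $\cB$ we consider
\begin{equation}\label{ball_problem}
\cL(\zeta,\vp)=\bigl(f_0,\ f_1,\ f_2+2\pi\si\,y(t)\,m\bigr)
\end{equation}
in two cases:
\begin{itemize}
\item[(A)] $a=1$, $f=0$, and $y=r$;
\item[(B)] $a\ge1$, $f=\cO(r^a)$ is supported in $\cU$, and $y=-\Lambda^{-1}\int_{\partial\cB}m\zeta$.
\end{itemize}

\begin{lemma}\label{lemma_ball}
In both cases \eqref{ball_problem} has a solution with $y,\zeta,\vp=\cO(r^a)$, with $\vp$ supported in $\cU$, and with $\vp=\vp(t,0)+\cO(r^a\di^{1/2})$. The function $\hat\zeta=\zeta-y(\Gamma+\log R)$ satisfies
\begin{equation}\label{hat_equation}
\cL(\hat\zeta,\vp)-f\in\cY^{a+\de}\quad\text{for }|x|\ge\ell/4 .
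\end{equation}
For $\ell/4\le|x|\le1/2$ we have
\begin{alignat}{2}
\hat\zeta&=g(t)-r\log(2R/r)+\cO(r\di^{1/2})&\qquad&\text{in case (A)},\label{case_A}\\
\hat\zeta&=y\bigl(1-\log(2R/r)\bigr)+\cO(r^a\di^{1/2})+\cO(r^{a+\de})&&\text{in case (B)}.\label{case_B}
\end{alignat}
Here $g=\cO(r)$, and $g>0$ provided that $\de$ is small enough.
\end{lemma}

\begin{proof}
Let $\cV=H^1(\cB)$, and let $\cM$ consist of the measures $\mu=q\,dx+\zeta\,dS$ with $q\in L^2(\cB)$ and $\zeta\in H^1(\partial\cB)$. With $q=-\partial_t\vp$, problem \eqref{ball_problem} takes the form \eqref{abstract}, where $A=f_0\,dx+f_1\,dS$ and
\[
G(\vp)=\int_\cB|\nabla\vp|^2,\qquad Q(\mu)=\int_\cB q^2+\si\int_{\partial\cB}\bigl(|\nabla\zeta|^2-2\zeta^2\bigr).
\]
In case (A), $\langle\mu,B\rangle=2\pi\si r\int m\zeta$. In case (B), $\langle\mu,B\rangle=\int f_2\zeta$, and we add the nonnegative term $2\pi\si\Lambda^{-1}(\int m\zeta)^2$ to $Q$.

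Comparing means on dyadic annuli, and using that $\partial_tm$ has zero integral in $x'$, we get
\begin{equation}\label{m_bounds}
\Bigl|\int m\zeta\Bigr|\les|\log b|^{1/2}\norm\zeta_{H^1},\qquad\Bigl|\int\partial_tm\,\zeta\Bigr|\les\ka\norm\zeta_{H^1}.
\end{equation}
Thus $Q$ is uniformly bounded, $\norm{\dot Q}\les t^{-3/2}$, and the higher derivatives of $Q$ are bounded by powers of $t^{-1}$. The hypotheses of Lemma~\ref{lemma_abstract} hold uniformly down to $t=0$. Cut off the sources near $t=0$ and apply the estimate in the proof of that lemma. For each $j$, the Gronwall factor from time $t'$ to time $t$ is at most $\exp(C_jt'^{-1/2})\le C_{j,\ep}\,r(t')^{-\ep}$. By induction, $N_j\le C_{j,\ep}\,r^{a-\ep}$ uniformly in the cutoff, which we then remove. Since waves in $\cB$ travel with speed one, $\vp$ is supported in $\cU$.

We now have bounds $O(r^{a-\ep})$ for $\Delta\vp$ in $L^6$ and for $\partial_n\vp$ in $L^8$. Since $\Delta_{\partial\cB}\Gamma=-2\pi m+\cO(1)$ for $|x|\le3/4$, we have the same bound for $\Delta_{\partial\cB}(\zeta-y\Gamma)$ in $L^2$ there. Hence $\vp$ and $\zeta-y\Gamma$ are $O(r^{a-\ep})$ in $C^{1/2}$, and so are all their time derivatives. Let $y_0(t)$ be the value of $\zeta-y\Gamma$ at the origin. Apply elliptic estimates on balls of radius $c\,\di$, alternately to $\zeta-y\Gamma-y_0$ and to $\vp-\vp(t,0)$, with all time derivatives treated as sources. This gives $\zeta,\vp=\cO(r^a)$, the expansion of $\vp$, and
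\[
\zeta=y\Gamma+y_0+\cO(r^a\di^{1/2}).
\]
Integrating against $m$, we find
\begin{equation}\label{y_0}
y_0=\int m\zeta-y(\gamma-\log b)+\cO(r^{a+\de}).
\end{equation}

Passing from $\zeta$ to $\hat\zeta$ removes the force $2\pi\si ym$. It creates errors $\cO(r^a)$ supported where $\di\les b$, which proves \eqref{hat_equation}. Also $\hat\zeta=-y\log R+y_0+\cO(r^a\di^{1/2})$. In case (B), \eqref{y_0} and the choice of $\Lambda$ give $y_0=y(1-\log(2/r))+\cO(r^{a+\de})$, which is \eqref{case_B}. In case (A), \eqref{case_A} holds with
\[
g=y_0+r\log(2/r)=(1-2\de)\frac rt+\int m\zeta+O(r).
\]
In this case $G$ and $Q$ do not depend on $t$ or $\de$. By \eqref{energy_identity} and \eqref{m_bounds}, $N_0\les\int_0^t\norm{\dot B}_{\cM^*}\les r|\log b|^{1/2}$. Hence $|\int m\zeta|\le C\de\,r/t$ for small $t$, with $C$ independent of $\de$. We fix $\de$ so small that $g\ge r/2t$.
\end{proof}

\subsection{The first approximation}
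Take $g$, $\hat\zeta$, and $\vp$ from case (A), and let $\phi_\rad$ be as in Proposition~\ref{prop_app}. Since $r(3t)=r^{1/3}$ and $r(t+Ct^2)\les r$, estimate \eqref{radial_bound} shows the following. In $\cU$, the function $\phi_\rad$ and all its derivatives are $O(r^{1/3-\ep})$. At depth $O(t^2)$, they are $O(r^{1-\ep})$.

On $\cB\cap\{|x|\ge\ell/2\}$, the radial solution is described by the pair $w_\rad=(-g,\phi_\rad\circ\Theta_{-g})$. This pair satisfies $\cF(w_\rad)=0$ and is small in $\cU$. The pair $(\hat\zeta,\vp)$ is small as well, because $r\les r^{1/3}\di$ in this region. By Lemma~\ref{lemma_Taylor} and \eqref{hat_equation}, the residual of $w_\rad+(\hat\zeta,\vp)$ belongs to $\cY^{1+\de}$, and it is supported in $\cU$.

Let $\phi_{\rm out}$ be the potential determined by $w_\rad+(\hat\zeta,\vp)$. Where $|x|\sim\ell$, we have $\phi_{\rm out}=c_0(t)+\cO(r^{4/3})$ for some $c_0=\cO(r)$. By \eqref{case_A}, the corresponding surface is, near the origin, a graph
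\[
x_3=k_{\rm out}(t,R)=k(R)+r\log(2R/r)+\cO(r\di^{1/2}).
\]
Near the origin we replace this graph and this potential by
\begin{align*}
x_3&=\chi(R/\ell)\,r\arccosh(R/r)+\bigl(1-\chi(R/\ell)\bigr)k_{\rm out},\\
\phi&=c_0(t)+\bigl(1-\chi(|x|/4\ell)\bigr)(\phi_{\rm out}-c_0(t)),
\end{align*}
and we reflect in $\{x_3=0\}$.

Where $\di\les\ell$, the new surface differs from $\cC$ by $\cO(r^{4/3})$, and $\phi=c_0+\cO(r^{4/3})$. Hence $\cH$ and $F_0$ are $\cO(r^{4/3}\di^{-2})$ there, and $V$ and $u$ are $\cO(r^{4/3}\di^{-1})$. The pressure is $\cO(1)$, which is also $\cO(r^{4/3}\di^{-2})$ in this region. The new surface is the normal graph over $\Si_0$ of a function $\cO(r\di^{1/2})$. We have thus obtained a pair $w_1$ on the reference family $\Om_0$ which is small in $\cU$, satisfies \eqref{app_structure}, and has residual
\begin{equation}\label{first_residual}
\cF(w_1)\in\cY^{1+\de},\quad\text{supported in }\cU .
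\end{equation}

\subsection{Corrections of higher order}

\begin{lemma}\label{lemma_parametrix}
Let $a\ge1$, and let $f\in\cY^a$ be defined on $\Om_0$ and supported in $\cU$. There exists $(\zeta,\vp)=\cO(r^a)$, supported in $\cU$, such that $\cL(\zeta,\vp)-f\in\cY^{a+\de}$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to $f=\cO(r^a)$.} At each time, solve
\[
(\Delta-1)\vp=f_0\ \text{ in }\Om_0,\qquad-\partial_n\vp=f_1\ \text{ on }\Si_0 .
\]
Stampacchia's truncation argument uses only \eqref{Sobolev}. For each $\ep>0$ and small $\eta>0$ it gives
\[
\norm\vp_{L^\infty}\le C_\eta\bigl(\norm{f_0}_{L^{3/2+\eta}(\Om_0)}+\norm{f_1}_{L^{2+\eta}(\Si_0)}\bigr)\le C_\ep r^{a-\ep}.
\]
Space derivatives are bounded by Schauder estimates at the scale $\di$. For time derivatives, apply $\partial_t+E(Vn)\cdot\nabla$, which is tangent to the moving boundary. Since $E(Vn)=\cO(\di)$, the commutators obey the same bounds as $f_0$ and $f_1$. By induction, $\vp=\cO(r^a)$. We multiply $\vp$ by $\prod_\pm\chi\bigl(2(1-|x\pm e_3|)/t\bigr)$ to place its support in $\cU$. This changes it only where $\di\ge t/2$, and there $\di^{-1}=\cO(1)$.

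Next, the even function
\[
\zeta(s)=-\frac1\si\int_0^s\bigl(\tanh s\ \zeta_\cC(s')-\zeta_\cC(s)\tanh s'\bigr)\,r^2\cosh^2s'\,f_2(s')\,ds'
\]
solves $\si J_\cC\zeta=f_2$. It is $\cO(r^a)$, because $|s|\le1/t$. We multiply it by $\chi(16R)$ and extend it by zero. By \eqref{J_comparison}, the error $f-\cL(\zeta,\vp)$ is the sum of an element of $\cY^{a+1}$ and a triple which is $\cO(r^a)$ and supported in $\cU$.

\emph{Step 2: the case $f=\cO(r^a)$.} The part of $f$ supported where $\di\les\ell$ lies in $\cY^{a+\de}$, so we may assume that $f=0$ for $|x|\le\ell$. For $|x|\ge\ell/2$, the upper half of $\Om_0$ is identified with $\cB$ by a map $\Theta_\xi$ with $\xi=\cO(r)$. Transfer $f$ to $\cB$, solve case (B) of Lemma~\ref{lemma_ball}, and transfer $(\hat\zeta,\vp)$ back. Near the origin, replace this pair by
\[
\chi(R/\ell)\,y\zeta_\cC+\bigl(1-\chi(R/\ell)\bigr)\hat\zeta,\qquad\vp(t,0)+\bigl(1-\chi(|x|/\ell)\bigr)\bigl(\vp-\vp(t,0)\bigr),
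\]
and extend it evenly.

For $|x|\ge3\ell$ the error is in $\cY^{a+\de}$, by \eqref{hat_equation} and Lemma~\ref{lemma_Taylor}. For $|x|\le3\ell$, the pair equals $(y\zeta_\cC,\vp(t,0))+\cO(r^{a+\de})$, by \eqref{Jacobi_field} and \eqref{case_B}. Since $J_\cC\zeta_\cC=0$, estimate \eqref{J_comparison} shows that its image under $\cL$ is in $\cY^{a+\de}$ there, and so is $f$.
\end{proof}

Starting from \eqref{first_residual}, apply Lemma~\ref{lemma_parametrix} to $f=-\cF(w_n)$ and add the result to $w_n$. The corrections are small because they are $\cO(r^{1+\de})$. By Lemma~\ref{lemma_Taylor} we obtain pairs $w_n$ with
\[
w_{n+1}-w_n=\cO(r^{1+n\de}),\qquad\cF(w_n)\in\cY^{1+n\de},
\]
and both of these are supported in $\cU$. As in Borel's lemma, if $t_n\to0$ fast enough, then
\[
w_\app=w_1+\sum_{n\ge1}\chi(t/t_n)(w_{n+1}-w_n)
\]
satisfies $w_\app-w_n=\cO(r^{1+n\de})$ for every $n$. Hence $\cF(w_\app)=\cO(r^\infty)$. The corresponding family $\Om_\app$ is necked, and $\phi_\app$ satisfies \eqref{app_structure}.

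\subsection{Estimate of the velocity}
It remains to prove \eqref{velocity_bound}. No logarithmic loss is allowed here, since the bound will be exponentiated in Gronwall's inequality.

The estimate outside $\cU'$ follows from \eqref{app_structure}. Fix $t$, and let $K$ be the least constant such that $|\nabla^ju|\le Kr^{1/2}\di^{1/2-j}$ in $\cU'$ for $j\le2$. By \eqref{app_structure}, these inequalities hold with constant $1$ where $\di\ge r^{1/3}$. In $\cU'$ we have $\partial_t^2\phi=\cO(r)$, while $u$ and $\nabla\partial_t\phi$ are $\cO(r^\de)$. Therefore \eqref{wave} gives
\begin{equation}\label{Laplace_bound}
|\Delta\phi|+\di\,|\nabla\Delta\phi|\le K'r^{1/2}\di^{-1/2}\ \text{ in }\cU',\qquad K'=\ka+o(1)K .
\end{equation}

Consider the slab $\Om_\app\cap\{0<x_3<r^{1/4}\}$. By Lemma~\ref{lemma_geometry}(ii), it lies in $\cU'$ and its horizontal sections are discs. Define there
\[
W(R,x_3)=\int_0^1\tau\,u_3(\tau R,x_3)\,d\tau .
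\]
For an incompressible flow, $R^2W$ would be the Stokes stream function. In general,
\begin{equation}\label{u_from_W}
u_3=2W+R\,\partial_RW,\qquad u_R=-R\,\partial_3W+R\int_0^1\tau\,\Delta\phi(\tau R,x_3)\,d\tau .
\end{equation}
We regard $W$ as a function on a domain of $\RR^4\times\RR$, radial in the first factor. The Laplacian is then $\Delta_5=\partial_R^2+3R^{-1}\partial_R+\partial_3^2$. Since $\Delta(2+R\partial_R)=(2+R\partial_R)\Delta_5$, we get from \eqref{Laplace_bound}
\[
|\Delta_5W|=\Bigl|\int_0^1\tau\,(\partial_3\Delta\phi)(\tau R,x_3)\,d\tau\Bigr|\le2K'r^{1/2}\di^{-3/2}.
\]

On the bottom of the slab $W=0$, by symmetry. On the top, $|W|\le r^{1/2}\di^{1/2}$. At a point of the lateral boundary at height $h$ we have $R\sim\di$, and the divergence theorem gives
\[
2\pi R^2W=\int_{\Om_\app\cap\{0<x_3<h\}}\Delta\phi-\int_{\Si_\app\cap\{0<x_3<h\}}(V-F_1).
\]
By \eqref{Laplace_bound} and Lemma~\ref{lemma_geometry}(iii), it follows that $|W|+\di\,|\nabla_\Si W|\les K'r^{1/2}\di^{1/2}$ on the lateral boundary.

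For $C_1$ large, the function $\di^{1/2}+C_1(x_3+r)^{1/2}$ is comparable to $\di^{1/2}$, and its Laplacian is at most $-\di^{-3/2}$. The maximum principle yields
\[
|W|\les K'r^{1/2}\di^{1/2}.
\]
Extend $W$ oddly in $x_3$, and take a ball of radius $c\,\di$ about a point with $\di\le r^{1/3}$. By Caccioppoli's inequality for $W$ and \eqref{u_from_W}, the mean of $|u|^2$ over the fluid part of this ball is $O(K'^2r\di)$. Now view \eqref{wave} as a linear elliptic equation for $\phi$, with source $\partial_t^2\phi+\cO(r^\infty)$ and Neumann data $V-F_1$. Local estimates give $|\nabla^ju|\les K'r^{1/2}\di^{1/2-j}$ for $j\le2$ at the center of the ball. Thus $K\le C\ka+o(1)K$, and so $K\les\ka$. This completes the proof of Proposition~\ref{prop_app}.

\section{Energy estimates}\label{sec_energy}

From now on the reference family is $\Om_\app(t)$, $0<t\le T$. For $w=(\xi,\psi)$ we put
\[
\cP(w)=\cF(\xi,\phi_\app+\psi).
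\]
Our aim is to solve $\cP(w)=0$. In this section we construct an approximate right inverse of $\cP'(w)$.

\begin{assumption}{\it
We take $T\le T_0$, where $T_0$ is small and fixed. All constants are independent of $T$. The integer $k_0$ measures a fixed loss of derivatives. It is increased finitely many times, independently of the order of the estimates.}
\end{assumption}

\subsection{Norms and the linearized system}
Since $\cP(0)=\cO(r^\infty)$, we can choose $0<c_j\le e^{-j^2}$ so small that the weight
\[
\omega(t)=\Bigl(\sum_{j\ge1}c_j\,r^{-j}\Bigr)^{-1}
\]
has the following property: every derivative of $\cP(0)$ is $O(\omega r^i)$ for every $i$. As a function of $1/t$, $\log(1/\omega)$ is convex, superlinear, and at most $1/(4t^2)+C$. Consequently,
\begin{equation}\label{weight}
e^{-1/t^2}\les\omega\le C_jr^j,\qquad\frac{\dot\omega}{\ka\omega}\to\infty\ \text{ as }t\to0,\qquad\frac{\dot\omega}\omega\les t^{-3}.
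\end{equation}
For symmetric functions on the space-time domain or on its lateral boundary, and for tuples of them, set
\[
|w|_k=\max_{i+j\le k}\ \sup\ \omega^{-1}r^{j-3i}\,|\partial_{t,x}^jw| .
\]
Let $\cX$ be the space on which all these norms are finite.

The space-time domain has bounded geometry at the scale $r$, and $r$ and $\omega$ vary by bounded factors at that scale. Let $S_\theta$, $\theta\ge1$, be the usual smoothing operator at the scale $r/\theta$, defined in charts, averaged over the symmetry group, and multiplied by $\chi(r^{-3}/\theta)$. Then, for $l\le k$,
\begin{equation}\label{smoothing}
|S_\theta w|_k\le C_k\theta^{k-l}|w|_l,\qquad|w-S_\theta w|_l\le C_k\theta^{l-k}|w|_k .
\end{equation}
In particular, the norms satisfy the usual interpolation inequalities.

In these charts, $\cP$ is a second order differential expression in $r^{-1}(E(\xi n),\psi)$, with smooth bounded coefficients up to a fixed power of $r$. For $|w|_{k_0},|w'|_{k_0}\le1$, the Moser inequalities and Taylor's formula give
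\begin{equation}\label{tame_P}
\begin{gathered}
|\cP(w)|_k\le C_k(1+|w|_{k+k_0}),\qquad|\cP'(w)w'|_0\les|w'|_{k_0},\\
|\cP(w+w')-\cP(w)-\cP'(w)w'|_0\les|w'|_{k_0}^2 .
\end{gathered}
\end{equation}

\begin{proposition}\label{prop_inverse}
Let $w,f\in\cX$ with $|w|_{k_0}\le1$. There exists $w'\in\cX$ such that
\begin{gather}
|w'|_k\le C_k\cT_k\quad\text{for all }k,\qquad\text{where }\ \cT_k=|f|_{k+k_0}+|w|_{k+k_0}|f|_{k_0},\label{tame_inverse}\\
|\cP'(w)w'-f|_0\les|\cP(w)|_{k_0}|w'|_{k_0}.\label{inverse_error}
\end{gather}
\end{proposition}

The proof occupies the rest of the section. Let $(\Om,\phi)$ be the configuration determined by $w$, and let $F$ be its residual. It differs from $(\Om_\app,\phi_\app)$ by $O(\omega r^{-C})$ in $C^{10}$. Hence the bounds involving few derivatives in Lemma~\ref{lemma_geometry} and Proposition~\ref{prop_app} remain valid for it. Set
\[
v=u+E(F_1n),\qquad D=\partial_t+v\cdot\nabla,
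\]
where $E$ is transported to $\Om$ by $\Theta_\xi$. Then $v\cdot n=V$, so $D$ is tangent to the moving boundary.

To a variation $w'=(\xi',\psi')$ we associate the displacement $Y=E(\xi'n_\app)\circ\Theta_\xi^{-1}$ and the good unknowns
\[
\zeta=Y\cdot n,\qquad\vp=\psi'\circ\Theta_\xi^{-1}-Y\cdot u .
\]
This change of unknowns is invertible and tame. Up to derivatives of $F$ along $Y$, or along its tangential part, the variation of the residual is
\begin{gather*}
\partial_tq+\dive(qu+\varrho\nabla\vp),\qquad\text{where }q=-\varrho\,(\partial_t+u\cdot\nabla)\vp/p',\\
D\zeta-(n\cdot\nabla u\cdot n)\zeta-\partial_n\vp,\qquad\si J\zeta-(\partial_np)\zeta+\varrho\,(\partial_t+u\cdot\nabla)\vp .
\end{gather*}
We replace $u$ by $v$ and use the identity
\begin{equation}\label{continuity_v}
D\varrho+\varrho\dive v=F_0+\dive(\varrho(v-u)).
\end{equation}
Dropping all terms that contain $F$, we arrive at the system
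\begin{subequations}\label{linearized}
\begin{alignat}{2}
(D+\dive v)q+\dive(\varrho\nabla\vp)&=f_0,\qquad q=-\varrho D\vp/p'&\quad&\text{in }\Om,\label{lin_0}\\
(D+\dive_\Si v)(\varrho\zeta)-\varrho\,\partial_n\vp&=\varrho f_1&&\text{on }\Si,\label{lin_1}\\
\si J\zeta-(\partial_np)\zeta+\varrho D\vp&=f_2&&\text{on }\Si .\label{lin_2}
\end{alignat}
\end{subequations}
Each dropped term is the product of a derivative of $F$, a derivative of $w'$, and a coefficient $O(r^{-C})$. Thus every solution of \eqref{linearized} satisfies \eqref{inverse_error}, and we need only find one that satisfies \eqref{tame_inverse}.

Let $\cV=H^1(\Om)$, and let $\cM$ be the space of measures $\mu=q\,dx+\varrho\zeta\,dS$ with the norm
\[
\norm\mu^2=\int_\Om q^2+\int_\Si\bigl(|\nabla\zeta|^2+(1+r\di^{-3})\zeta^2\bigr).
\]
Both spaces consist of symmetric elements. We identify the spaces at different times by transporting functions and measures along the flow of $v$. The pairing is then independent of time, and $\dot\vp=D\vp$. Norms are always computed at the current time. System \eqref{linearized} becomes \eqref{abstract}, with
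\[
G(\vp)=\int_\Om\varrho|\nabla\vp|^2,\qquad Q(\mu)=\int_\Om\frac{p'}\varrho q^2+\int_\Si\bigl(\si|\nabla\zeta|^2-(\si|\II|^2+\partial_np)\zeta^2\bigr).
\]
It is convenient to put $B=E(f_2/\varrho)$ and to add $\varrho B/p'$ to $q$. The sources in \eqref{abstract} are then $B\in\cV$ and
\[
A=f_0\,dx+\varrho f_1\,dS+\partial_t\bigl((\varrho B/p')\,dx\bigr)\in\cM .
\]

\subsection{The energy and its negative direction}
Let $\bG(\vp)=G(\vp)+\int_\Om\vp^2$, and let $\bM=\bG^{-1}$ be the dual form on $\cV^*$. By \eqref{Sobolev}, $\bM(\mu)\les\norm\mu^2$.

\begin{lemma}\label{lemma_forms}
(i) The forms $G$, $\bG$, $\bM$, $Q$ are uniformly bounded on their respective spaces, and their time derivatives are $O(\ka)$.

(ii) There exist a constant $K$ and a linear functional $l$ such that $\bQ=Q+K\bM$ satisfies, for every $\eta>0$,
\begin{equation}\label{coercive}
\bQ(\mu)\ge c\norm\mu^2-C\,l(\mu)^2,\qquad|l(\mu)|\le\eta\norm\mu+C_\eta r^{-2}\bM(\mu)^{1/2}.
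\end{equation}

(iii) There is a smooth $\mu_*(t)\in\cM$ with $\norm{\mu_*}\les1$, $\bQ(\mu_*)\le-c$, and $\bM(\mu_*)\les r^4$. For fixed $w$, each derivative of its densities is bounded by a power of $r^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{app_structure}, $\nabla p=\cO(r\di^{\de-1}+r^2\di^{-3})$ in $\cU'$ for the approximate solution. Since $|v|\les\ka\di$ on $\Si$, it follows that
\begin{equation}\label{Taylor_coefficient}
|\partial_np|+|D\partial_np|\le o(1)\,(1+r^2\di^{-4}).
\end{equation}
Also $|\II|\les1+r\di^{-2}$, so $Q$ is uniformly bounded. By \eqref{velocity_bound} and \eqref{continuity_v}, $|\nabla v|+|D\varrho|\les\ka$. This bounds the derivatives of all the volume integrals, and hence also $\dot\bM=-\bM\dot\bG\bM$.

If $\mu$ is constant in time, then $D\zeta=h\zeta$ with $h=-\dive_\Si v-D\log\varrho$. Estimate \eqref{velocity_bound} gives $|h|\les\ka$ and
\[
|\nabla h|\les\ka\,r^{1/2}\di^{-3/2},\qquad\bigl|D|\II|^2\bigr|\les|\II|\,|\nabla^2v|+|\II|^2|\nabla v|\les\ka(1+r\di^{-3}).
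\]
This bounds the derivative of the surface integral and proves (i).

For an even function $\zeta$ on $\RR$, expansion in Legendre polynomials of $\tanh s$ gives
\[
\int|\partial_s\zeta|^2\,ds\ge6\int\zeta^2\sech^2s\,ds-3\Bigl(\int\zeta\sech^2s\,ds\Bigr)^2 .
\]
Let $l(\mu)=\int\chi(|s|/s_0)\,\zeta\sech^2s\,ds$. For $s_0$ large, the right side is at least $5\int\zeta^2\sech^2s\,ds-6\,l(\mu)^2$. Apply this to the restriction of $\zeta$ to $\{|x|\le\eta_0\}$, extended by a constant. If $\eta_0$ is small, Lemma~\ref{lemma_geometry}(ii) shows that in this region the metric is nearly conformal to $ds^2+d\vartheta^2$, and
\[
|\II|^2\,dS\le3\sech^2s\,ds\,d\vartheta+C\,dS .
\]
Since $3<5$, we conclude with the help of \eqref{Taylor_coefficient} and \eqref{Hardy} that
\[
Q(\mu)\ge c\norm\mu^2-C\,l(\mu)^2-C\int_\Si\zeta^2 .
\]

We claim that $\int_\Si\zeta^2\le\eta\norm\mu^2+C_\eta\bM(\mu)$. By \eqref{Hardy}, the region $\{\di\le2\eta_1\}$ contributes at most $C\eta_1\norm\mu^2$. On $\{\di\ge\eta_1\}$ the geometry is uniformly smooth. There we extend $(1-\chi(\di/\eta_1))\zeta$ to a function supported in a thin boundary layer. The $L^2(\Om)$ norm of this function is an arbitrarily small multiple of $\norm\mu$, and its $H^1$ norm is $O(\norm\mu)$, with a constant depending on the layer. Pairing it with $\mu$ proves the claim, and with it the first inequality in \eqref{coercive}.

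Next, $l(\mu)=\int_\Si\varrho\zeta h_0$ for a function $h_0$ supported where $\di\les r$, with $|h_0|+r|\nabla h_0|\les r^{-2}$. Extend $h_0$ to a layer of thickness $\eta^2r^2$. The extension has $L^2$ norm $O(\eta)$ and $H^1$ norm at most $C_\eta r^{-2}$. Since $l(\mu)=\langle\mu,h_0\rangle-\int_\Om qh_0$, the second inequality in \eqref{coercive} follows.

For (iii), note that $(\partial_s^2+2\sech^2s)\sech s=\sech s$. Hence, for $s_1$ large, the surface part of $Q$ evaluated at $\zeta_*=\chi(|s|/s_1)\sech s$ is less than a negative constant. Let $q_*\,dx$ be the measure obtained by spreading $-\varrho\zeta_*\,dS$ smoothly along inner normal segments of length $K_1r^2$, and let $\mu_*=q_*\,dx+\varrho\zeta_*\,dS$. Then
\[
\int_\Om q_*^2\les K_1^{-1},\qquad|\langle\mu_*,\vp\rangle|\les K_1^{1/2}r^2\norm{\nabla\vp}_{L^2}.
\]
It suffices to fix $K_1$ large.
\end{proof}

\begin{lemma}\label{lemma_eigen}
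There exist smooth $\la(t)\sim r^{-2}$ and $Z(t)\in\cM$ such that
\[
\bQ Z=-\la^2\bM Z,\qquad\bQ(Z)=-1,\qquad\norm Z\les1 .
\]
The form $\bQ$ is uniformly coercive on $\{\mu:\bQ(\mu,Z)=0\}$, and
\begin{equation}\label{Z_dot}
|\dot\la|/\la+\norm{\dot Z}+\la\,\bM(\dot Z)^{1/2}\les\ka .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{coercive},
\begin{equation}\label{Garding}
c\norm\mu^2\le\bQ(\mu)+Cr^{-4}\bM(\mu).
\end{equation}
The embedding $\cM\subset\cV^*$ is compact, so $\bQ/\bM$ attains its minimum $-\la^2$. We have $\la\les r^{-2}$ by \eqref{Garding} and $\la\gtrsim r^{-2}$ by Lemma~\ref{lemma_forms}(iii). Normalize a minimizer $Z$ by $\la^2\bM(Z)=1$. Then \eqref{Garding} gives $\norm Z\les1$, and \eqref{coercive} gives $l(Z)\neq0$.

If $\bQ(\mu,Z)=0$, choose $\tau$ with $l(\mu-\tau Z)=0$. Then
\[
\bQ(\mu)=\bQ(\mu-\tau Z)+\tau^2\ge c\norm{\mu-\tau Z}^2+\tau^2\gtrsim\norm\mu^2 .
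\]
In particular the eigenvalue is simple and isolated, so $\la$ and $Z$ can be taken smooth in $t$.

Differentiate $(\bQ+\la^2\bM)Z=0$ and test with $Z$. This gives $|\dot\la|\les\ka\la$. Write $\dot Z=\tau Z+Z^\perp$, where $Z^\perp$ is orthogonal to $Z$ for $\bQ$, hence also for $\bM$. The normalization gives $|\tau|\les\ka$. Testing with $Z^\perp$ gives
\[
(\bQ+\la^2\bM)(Z^\perp)=-(\dot\bQ+\la^2\dot\bM)(Z,Z^\perp)\les\ka\bigl(\norm{Z^\perp}+\la\,\bM(Z^\perp)^{1/2}\bigr),
\]
and \eqref{Z_dot} follows.
\end{proof}

\subsection{No time derivatives}\label{sec_low}
By \eqref{Garding} and Poincar\'e's inequality, Lemma~\ref{lemma_abstract} applies on compact subintervals of $(0,T]$. Let $S_j(t)$ be the norm of $\partial_t^j(A,B)$ in $\cM\times\cV$, and write $N=N_0$ and $S=S_0$. In \eqref{abstract} we may replace $(G,Q)$ by $(\bG,\bQ)$, at the cost of adding $(-\vp\,dx,K\bM\mu)$ to the sources. This pair has norm $O(N)$ in $\cM\times\cV$. Therefore
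\begin{equation}\label{E_low}
\Bigl|\frac d{dt}\bigl(\bG(\vp)+\bQ(\mu)\bigr)\Bigr|\les(\ka N+S)N .
\end{equation}

Set $a_1=-\bQ(\mu,Z)$ and $a_2=\la\langle Z,\vp\rangle$. The equations and Lemma~\ref{lemma_eigen} give
\[
\dot a_1=\la a_2-\bQ(A,Z)+O(\ka N),\qquad\dot a_2=\la a_1+\la\langle Z,B\rangle+O(\ka N).
\]
Thus $\alpha=a_1+a_2$ and $\beta=a_1-a_2$ satisfy
\begin{equation}\label{alpha_equation}
\dot\alpha=\la\alpha+O(\ka N+S),\qquad\dot\beta=-\la\beta+O(\ka N+S).
\end{equation}
Define
\[
\Phi=\bG(\vp)+\bQ(\mu)+\alpha\beta+\beta^2=\bigl(\bG(\vp)-a_2^2\bigr)+\bQ(\mu-a_1Z)+\beta^2 .
\]
The three terms on the right are nonnegative, the first because $\la^2\bM(Z)=1$. By Lemma~\ref{lemma_eigen}, \eqref{E_low}, and \eqref{alpha_equation},
\begin{equation}\label{Phi_equation}
\Phi+\alpha^2\sim N^2,\qquad\dot\Phi\le C(\ka N+S)N .
\end{equation}

We want a solution with $\alpha(T)=0$. Suppose for now that $(A,B)$ vanishes for $t\le t_1$. To adjust $\alpha$ while keeping the solution smooth, we use a short pulse ending at an earlier time $t_0$, which will later tend to zero. Let $\tau=r(t_0)^3$ and
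\[
A_*(t)=\tau^{-1}\chi_0\bigl((t-t_0)/\tau\bigr)\mu_*(t),
\]
where $\chi_0\in C_c^\infty(-1,0)$ is nonnegative with integral one. Let $U_*$ be the solution with sources $(A_*,0)$ that vanishes for $t\le t_0-\tau$.

Since $\la\tau\to0$, \eqref{alpha_equation} and \eqref{Phi_equation} give $N\les1$ for $U_*$ on $[t_0-\tau,t_0]$. Also $\bQ(\mu_*,Z)^2\ge-\bQ(\mu_*)\ge c$, so the equations for $a_1$ and $a_2$ give $|\alpha(t_0)|\gtrsim1$. Thus $U_*(t_0)$ lies in a cone $\{\Phi\le C_1\alpha^2\}$, with $C_1$ independent of $t_0$. For a homogeneous solution in this cone we have $\frac d{dt}\alpha^2\ge\la\alpha^2$ and $\dot\Phi\les\ka\alpha^2$. Since $\ka\ll\la$, the cone is invariant, and
\begin{equation}\label{growth}
|\alpha(t)|\gtrsim\exp\Bigl(\frac12\int_{t_0}^t\la\Bigr)\quad\text{for }U_*\text{ on }[t_0,T].
\end{equation}

Take the solution with sources $(A,B)$ that vanishes for $t\le t_1$, and add to it the multiple $\nu U_*$ which makes $\alpha(T)=0$. The sum satisfies $\Phi(t_0)\le C_1\alpha(t_0)^2$. Let $\tilde\omega$ be a Lipschitz weight with
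\begin{equation}\label{admissible}
C_2\ka\le\dot{\tilde\omega}/\tilde\omega\le r^{-1},
\end{equation}
and let $\bar N$ and $\bar S$ be the suprema of $N/\tilde\omega$ and $S/\tilde\omega$ on $[t_0,T]$. Integrate the equation for $\alpha$ backward from $T$, and \eqref{Phi_equation} forward from $t_0$. We obtain
\[
|\alpha|\les\Bigl(\sup_{t\le T_0}\frac\ka\la\Bigr)(\bar N+\bar S)\,\tilde\omega,\qquad\Phi\les\alpha(t_0)^2+C_2^{-1}(\bar N+\bar S)^2\,\tilde\omega^2 .
\]
Fixing $C_2$ large and then $T_0$ small, we conclude that $\bar N\les\bar S$.

By \eqref{weight}, the weight $\tilde\omega=\omega\min(r,r_i)^{3i}$ satisfies \eqref{admissible} if the constant $r_i>0$ is small enough. Hence, for every $i\ge0$,
\begin{equation}\label{low_estimate}
\sup_{[t_0,T]}\omega^{-1}r^{-3i}N_0\le C_i\sup_{(0,T]}\omega^{-1}r^{-3i}S_0 .
\end{equation}
In particular, $\alpha(t_1)$ is bounded independently of $t_0$. Then \eqref{growth} gives $|\nu|=O(e^{-1/r(t_0)})$ as $t_0\to0$. By \eqref{weight}, it follows that $\nu A_*\to0$ in $\cX$. For the same reason, the interval $[t_0-\tau,t_0]$ contributes $o(1)$ to the left side of \eqref{low_estimate}.

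\subsection{Higher time derivatives}
We estimate the solution just constructed, now including $\nu A_*$ in $A$. The coefficients of $G^{(i)}$ and $Q^{(i)}$ are polynomials in derivatives of $v$, $n$, and the coefficients of $G$ and $Q$. Each derivative costs at most $r^{-1}$, and the terms containing $w$ carry a factor $\omega$, which absorbs any fixed power of $r$. Thus
\begin{equation}\label{form_derivatives}
\norm{G^{(i)}}+\norm{Q^{(i)}}\le C_i\,r^{-i}\bigl(r^{-2}+r\,|w|_{i+k_0-1}\bigr).
\end{equation}
For $j\ge1$, put
\[
\Pi_j=\sum_{i=1}^jr^{-i}\bigl(r^{-3}+|w|_{i+k_0}\bigr)N_{j-i}+r^{-2}\sum_{i\le j+1}S_i .
\]
In \eqref{energy_identity}, the only terms of $\dot A_j$ and $\dot B_j$ that contain $(\mu_j,\vp_j)$ are $j\dot G\vp_j$ and $-j\dot Q\mu_j$. For these we use Lemma~\ref{lemma_forms}(i), and for the others \eqref{form_derivatives}. This gives
\[
\dot\cE_j\le C_j\bigl(\ka N_j^2+\Pi_j^2\bigr).
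\]

The equations for $(\mu_{j-1},\vp_{j-1})$ bound $\mu_j$ in $\cV^*$ and $\vp_j$ in $\cM^*$, hence in $L^2(\Om)$. They show that $r^{-2}\bM(\mu_j)^{1/2}+\norm{\vp_j}_{L^2}\le C_j\Pi_j$. Together with \eqref{Garding}, this yields
\[
N_j^2\le C\cE_j+C_j\Pi_j^2,\qquad\text{and so}\qquad\dot\cE_j\le C_j\ka\,\cE_j+C_j'\ka\,\Pi_j^2 .
\]

By \eqref{weight}, the logarithmic derivative of $\omega r^{3i-j}$ exceeds any given multiple of $\ka$ for small $t$. Since $\cE_j$ vanishes near $t=0$, Gronwall's inequality shows that the quantities
\[
\mathscr N_{i,j}=\sup_{(0,T]}\omega^{-1}r^{j-3i}N_j
\]
satisfy
\[
\mathscr N_{i,j}\le C_{i,j}\sum_{l=1}^j\bigl(\mathscr N_{i+1,j-l}+|w|_{l+k_0}\,\mathscr N_{i,j-l}\bigr)+C_{i,j}\cT_{i+j}+o(1).
\]
Here $o(1)$ refers to $t_0\to0$. By interpolation and $|w|_{k_0}\le1$,
\begin{equation}\label{T_interpolation}
|w|_{l+k_0}\cT_{k-l}\le C_k\cT_k\qquad\text{for }0\le l\le k .
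\end{equation}
Induction on $j$, starting from \eqref{low_estimate}, gives $\mathscr N_{i,j}\le C_{i,j}\cT_{i+j}+o(1)$.

Let $t_0\to0$ along a subsequence. The pulse disappears in the limit. For general sources, apply the result to $(1-\chi(t/t_1))(A,B)$, whose bounds are uniform in $t_1$, and let $t_1\to0$. We obtain a solution of \eqref{linearized} on $(0,T]$ with
\begin{equation}\label{time_estimate}
\mathscr N_{i,j}\le C_{i,j}\cT_{i+j}\qquad\text{for all }i,j\ge0 .
\end{equation}

\subsection{Space derivatives}
Let $X_{j,s}(t)$ be the sum of the norms of $(rD)^j\vp$ in $H^s(\Om/r)$ and of $(rD)^j\zeta$ in $H^s(\Si/r)$, where $\Om/r$ is the dilated domain. The dilated domains have uniformly bounded geometry.

At each time, \eqref{lin_0} and \eqref{lin_1} form a Neumann problem for $\vp$, with leading sources $D^2\vp$ and $D\zeta$. Equation \eqref{lin_2} is an elliptic equation for $\zeta$, with leading source $D\vp$. After dilation, all coefficients are uniformly bounded. Apply $(rD)^j$ and use the standard elliptic estimates and the trace theorem. For integers $s\ge1$ we get
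\[
X_{j,s+1}\le C_{j,s}\Bigl(X_{j+2,s-1}+X_{j+1,s}+\sum_{l\ge1}\ \sum_{j'+s'\le j+s+1-l}\bigl(1+|w|_{l+k_0}\bigr)X_{j',s'}+\norm{(rD)^jf}_{H^s}\Bigr).
\]
For $s\le1$, \eqref{time_estimate} bounds $X_{j,s}$ up to a fixed power of $r$, which we absorb by increasing $k_0$. We now use induction on $j+s$ and, for fixed $j+s$, on $s$. With \eqref{T_interpolation}, this gives
\[
\sup_{(0,T]}\omega^{-1}r^{-3i}X_{j,s}\le C_{i,j,s}\,\cT_{i+j+s}.
\]
Finally, use the Sobolev embedding, write $\partial_t=D-v\cdot\nabla$, and return from $(\zeta,\vp)$ to $w'$. Each step loses a fixed number of derivatives. This proves \eqref{tame_inverse}, and with it Proposition~\ref{prop_inverse}.

\section{Conclusion}\label{sec_conclusion}

We first solve $\cP(w)=0$ and then read off the two theorems.

\subsection{The iteration}
Let $\theta_0\ge2$ and $\theta_{n+1}=\theta_n^{5/4}$, and put $w_0=0$. Given $w_n$, let $w_n'$ be provided by Proposition~\ref{prop_inverse} for $w=w_n$ and $f=-\cP(w_n)$, and set
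\[
w_{n+1}=w_n+S_{\theta_n}w_n' .
\]
We claim that if $\theta_0$ is large and then $T$ is small, we have for all $n$
\begin{equation}\label{induction}
|w_n|_{2k_0}\le1,\qquad|\cP(w_n)|_0\le\theta_n^{-1}.
\end{equation}
This is true for $n=0$, since $|\cP(0)|_0\to0$ as $T\to0$. Assume that it holds up to the index $n$. The constants below do not depend on $n$, $\theta_0$, or $T$.

By \eqref{tame_P} and \eqref{tame_inverse}, for $i\le n$ and all $k$,
\[
|\cP(w_i)|_k+|w_i'|_k\le C_k\bigl(1+|w_i|_{k+2k_0}\bigr).
\]
Hence \eqref{smoothing} gives
\[
1+|w_{i+1}|_{k+2k_0}\le C_k\theta_i^{2k_0}\bigl(1+|w_i|_{k+2k_0}\bigr).
\]
Since $\prod_{i<n}\theta_i\le\theta_n^4$ and $C_k^n\le C_k'\theta_n$, we obtain
\begin{equation}\label{high_norms}
|\cP(w_n)|_k+|w_n'|_k\le C_k\theta_n^{9k_0}\qquad\text{for all }k .
\end{equation}

The exponent in \eqref{high_norms} does not depend on $k$. Interpolating with \eqref{induction}, we get $|\cP(w_n)|_k\le C_k\theta_n^{-7/8}$ for every $k$. Then \eqref{tame_inverse} gives $|w_n'|_0\les\theta_n^{-7/8}$, and a second interpolation gives
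\begin{equation}\label{increments}
|w_n'|_k\le C_k\theta_n^{-3/4}\qquad\text{for all }k .
\end{equation}
The same bound holds for the earlier indices, so $|w_{n+1}|_{2k_0}\les\sum_i\theta_i^{-3/4}$. By \eqref{tame_P}, \eqref{inverse_error}, and \eqref{smoothing},
\[
|\cP(w_{n+1})|_0\les|w_n'|_{k_0}^2+|\cP(w_n)|_{k_0}|w_n'|_{k_0}+|w_n'-S_{\theta_n}w_n'|_{k_0}\les\theta_n^{-3/2}.
\]
For $\theta_0$ large, these two estimates give \eqref{induction} for $n+1$.

By \eqref{increments}, the sequence $w_n$ converges in $\cX$. Its limit $w$ satisfies $\cP(w)=0$.

\subsection{Proof of Theorems~\ref{main_theorem} and~\ref{second_theorem}}
The limit $w$ is $\cO(r^\infty)$. It therefore defines a smooth symmetric solution of \eqref{Euler} on $(0,T]$ whose domains are necked and whose potential satisfies \eqref{app_structure}. By Lemma~\ref{lemma_geometry}, its boundary is an embedded sphere, $r^{-1}\Si(t)$ converges to the unit catenoid, and $\max|\II|=(\sqrt2+o(1))/r$.

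Let the first flow consist of the radial solution $\phi_\rad$ and its mirror image, for $|t|\le T$. Since $g(t)>0$ for $t\neq0$, the two balls are at positive distance except at $t=0$. This flow clearly satisfies (iv). Let the second flow agree with the first for $t\le0$, and with the solution just constructed for $t>0$. We check (iv) for it.

On any region $\{|x|\ge c\}$, its boundary is the normal graph over the two unit spheres of a function which is $\cO(r)$. Its potential differs there by $\cO(r)$ from a smooth extension of $\phi_\rad$. These functions vanish to infinite order at $t=0$, so the flow is smooth across $t=0$ away from the origin.

In $\cU'$, \eqref{app_structure} gives $|u|+|\varrho-1|=O(r^{\de/2})$. Thus $\cH=p(\varrho)/\si\to2$ uniformly on $\Si(t)$. Together with Lemma~\ref{lemma_radial}, this also gives $|u|+|\varrho-1|\le\ep_0$ everywhere, after decreasing $T$.

Mass and energy are conserved on each side of $t=0$, because the solution is smooth there. The region $\{|x|\le c\}$ contributes $O(c^2)$ to each of them, uniformly in $t$. Hence they are continuous at $t=0$, and so they are constant on $[-T,T]$.

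This proves Theorem~\ref{second_theorem}. Applying the symmetry $(t,u)\mapsto(-t,-u)$ to the second flow proves Theorem~\ref{main_theorem}. \qed

\end{document}
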